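\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}

\begin{document}

\title[Water Waves Touching the Bottom]
{Well-Posedness and Curvature Blow-up\\ for Water Waves Touching the Bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local well-posedness for gravity water waves without any lower bound on the depth. In any dimension, the initial surface may be any sufficiently regular graph lying weakly above a smooth bottom, and the two may touch on an arbitrary closed set. The time of existence is also uniform in the shallowness parameter, which justifies the Saint-Venant equations for such data. Finally, we construct a smooth wave that touches a flat bottom at one point and whose curvature blows up in finite time, while its slope stays arbitrarily small. The proof adapts the approach of Jeon and Zlato\v s to touching g-SQG patches.
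\end{abstract}

\maketitle

\section{Introduction and main results}\label{S1}

\textbf{Background and motivation.}
An irrotational layer of ideal fluid moving under gravity is described by the water wave system
\begin{equation}\label{WW}
\partial_t\eta=\eps^{-1}G\psi,\qquad
\partial_t\psi=-\eta-\frac12|\nabla\psi|^2
+\frac{(G\psi+\eps\nabla\eta\cdot\nabla\psi)^2}{2(1+\eps^2|\nabla\eta|^2)},
\end{equation}
which we consider on $\bbT^d=(\bbR/2\pi\mathbb Z)^d$, $d\ge1$. The fluid occupies
\[
\Omega\coloneqq\{(x,y)\in\bbT^d\times\bbR:\ \eps b(x)<y<\eps\eta(t,x)\},
\]
where $b\in C^\infty(\bbT^d)$ is fixed, $\psi$ is the value of the velocity potential on the surface, and $G$ is the Dirichlet-Neumann operator of $\Omega$. The parameter $\eps\in(0,1]$ is the ratio of the vertical and horizontal length scales, and gravity equals $\eps^{-1}$ in these units. With $h\coloneqq\eta-b$ the depth, the formal limit of \eqref{WW} as $\eps\to0$ is the Saint-Venant system
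\begin{equation}\label{SV}
\partial_t\eta=-\nabla\cdot(h\nabla\psi),\qquad
\partial_t\psi=-\eta-\frac12|\nabla\psi|^2 .
\end{equation}

Local well-posedness of water waves for large Sobolev data was proved by Wu \cite{Wu97,Wu99} in infinite depth and by Lannes \cite{La05} in finite depth, and Alazard, Burq, and Zuily \cite{ABZ14,ABZ16} extended it to rough surfaces and arbitrary bottoms. Convergence to \eqref{SV} is due to Kano and Nishida \cite{KN} for analytic data, and to Iguchi \cite{Ig} and Alvarez-Samaniego and Lannes \cite{AL} for Sobolev data (see also the monograph \cite{La13}). All these finite depth results assume that
\begin{equation}\label{hmin}
h\ge h_{\min}>0,
\end{equation}
and the times of existence that they provide depend on $h_{\min}$.

Much less is known when the depth vanishes. If the surface meets the bottom at a small positive angle, de Poyferr\'e \cite{dP} obtained a priori estimates, and Ming and Wang \cite{MW} proved well-posedness for $d=1$ with surface tension. These works replace \eqref{hmin} by a lower bound on the angle. The system \eqref{SV} is well-posed if $\sqrt h$ is regular, by the method of Makino, Ukai, and Kawashima \cite{MUK}, and Lannes and M\'etivier \cite{LM} solved the one-dimensional shoreline problem for it and for the Green-Naghdi equations. To our knowledge, it has remained open whether \eqref{hmin} can simply be removed from the local theory for \eqref{WW}, and whether \eqref{SV} can be derived from \eqref{WW} in Sobolev spaces without it. Theorems \ref{T1} and \ref{T2} answer both questions affirmatively.

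A second motivation is the formation of singularities. Smooth water waves can overturn \cite{CCFGL} and can collide with themselves \cite{CCFGG,CS}, but in both scenarios the curvature of the surface stays bounded. Blow-up is also known for waves that have a corner from the start \cite{CEG}, and at dry points of solutions to the model \eqref{SV} \cite{CFOPP}. We do not know of an earlier example in which an initially smooth surface, evolving by \eqref{WW}, develops infinite curvature. Theorem \ref{T3} provides one within our well-posedness class.

Our approach comes from the work of Jeon and Zlato\v s \cite{JZ} on g-SQG patches whose boundaries touch. They showed that after the norms of the boundaries are added with suitable weights, which are positive under a sign condition, the worst interaction of two boundaries carries as a factor the mismatch of their tangents. Curves that do not cross are nearly parallel wherever they are close, so the resulting estimate does not depend on their distance. Solutions are then obtained from slightly separated data, and uniqueness is proved in an $L^2$-type distance. Near-parallelism had been used earlier for patches touching a wall \cite{KYZ}, and Zlato\v s proved well-posedness and blow-up for the Muskat problem with an interface touching a flat bottom \cite{Z1,Z2}. We carry out this scheme for the pair formed by the water surface and the bottom.

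\bigskip
\textbf{Potentials on domains with dry regions.}
We call $\{h>0\}$ the \emph{wet set} and $\{h=0\}$ the \emph{dry set}. The symbols $\nabla$ and $\Delta$ refer to all the space variables on which a function depends. For a function $W$ on $\overline\Omega$ we write
\[
W^+(x)\coloneqq W(x,\eps\eta(x)),\qquad W^-(x)\coloneqq W(x,\eps b(x)),
\]
and we let $N^+\coloneqq(-\eps\nabla\eta,1)$ and $N^-\coloneqq(-\eps\nabla b,1)$. Throughout the paper,
\[
s\coloneqq\lfloor d/2\rfloor+1\qquad\text{and}\qquad k_0\coloneqq2s+6 .
\]

\begin{definition}\label{D1}
Let $\eta\in H^{k_0-1}$ satisfy $\eta\ge b$, and let $f\in H^{s+3}$. Then $F=\cH f$ is the harmonic function on $\Omega$ that has a bounded gradient, is $C^1$ up to the surface and the bottom over the wet set, and satisfies $F^+=f$ and $N^-\cdot(\nabla F)^-=0$ there. We let $Gf\coloneqq N^+\cdot(\nabla F)^+$ on the wet set and $Gf\coloneqq0$ on the dry set.
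\end{definition}

Lemma \ref{Lext} shows that $\cH f$ exists and is unique, and that the surface traces of its derivatives extend canonically to $\bbT^d$, as limits of the traces for positive depth. For $z=(\eta,\psi)$ we let $\phi\coloneqq\cH\psi$ and $(V,B)\coloneqq(\nabla_x\phi,\phi_y)^+$. The \emph{pressure} and the \emph{Taylor coefficient} are
\begin{equation}\label{press}
p\coloneqq\cH\Big(\eta+\frac12|(\nabla\phi)^+|^2\Big)-\frac12|\nabla\phi|^2-\frac y\eps,
\qquad \fa(z)\coloneqq-\eps\,p_y^+ ,
\end{equation}
and we measure the size of $z$ by
\[
\Lambda_k(z)\coloneqq1+\|z\|_{H^k}+\eps^{-1/2}\|\nabla^{k+1}\phi\|_{L^2(\Omega)} .
\]

\bigskip
\textbf{Solutions to \eqref{WW} and the main results.}

\begin{definition}
A \emph{solution} to \eqref{WW} or \eqref{SV} on $[0,T]$ is a pair $z=(\eta,\psi)$ in $L^\infty([0,T];H^{k_0-1})\cap C^1([0,T];H^1)$ that satisfies $\eta\ge b$ and the equations on all of $\bbT^d$. It is \emph{smooth} if $z\in C^1([0,T];C^\infty)$.
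\end{definition}

Our first result is well-posedness with no hypothesis on the depth.

\begin{theorem}\label{T1}
For each $M\ge1$ there are $T,C>0$, depending only on $d,b,M$, such that the following holds for every $\eps\in(0,1]$. If $z_0=(\eta_0,\psi_0)$ satisfies
\begin{equation}\label{data}
\eta_0\ge b,\qquad \|z_0\|_{H^{k_0+1}}\le M,\qquad \fa(z_0)\ge M^{-1},
\end{equation}
then \eqref{WW} has a unique solution $z$ on $[0,T]$ with $z(0)=z_0$, and its dry set is transported by $V$. If $z_0\in H^{k+1}$ with $k\ge k_0$, then $\sup_{t\le T}\Lambda_k(z(t))$ is bounded in terms of $d,b,M,k$, and $\|z_0\|_{H^{k+1}}$. In particular, $z$ is smooth if $z_0$ is. Any two such solutions satisfy
\[
\sup_{t\le T}\|z(t)-z'(t)\|_{L^2}\le C\|z_0-z_0'\|_{H^1}.
\]
\end{theorem}

\emph{Remarks.}
1. The condition on $\fa$ is the usual Taylor sign condition. By Lemma \ref{Lpt}(c), it follows from the other two conditions in \eqref{data} (with a larger $M$) when the bottom is flat or $\eps$ is small.

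2. The time $T$ does not depend on $\min(\eta_0-b)$, so the theorem also improves the known results when $\eta_0>b$.

3. Since $h$ is non-negative and $C^1$ on all of $\bbT^d$, every touch is tangential. Shorelines with a positive contact angle are not covered.

4. Our estimates propagate $\Lambda_k$ without loss. The extra derivative of $z_0$ serves only to bound $\Lambda_k$ for the approximating data. We have not tried to optimize $k_0$.
\smallskip

Uniformity in $\eps$ gives the shallow water limit in the presence of dry regions.

\begin{theorem}\label{T2}
For each $M\ge1$ there are $\eps_0,T,C>0$ such that if $\eta_0\ge b$ and $\|z_0\|_{H^{k_0+1}}\le M$, then \eqref{SV} has a unique solution $z^0$ on $[0,T]$ with datum $z_0$. For each $\eps\le\eps_0$, the solution $z^\eps$ to \eqref{WW} with the same datum exists on $[0,T]$ and
\[
\sup_{t\le T}\|z^\eps(t)-z^0(t)\|_{L^2}\le C\eps^2 .
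\]
Moreover, $z^\eps\to z^0$ in $C([0,T];H^r)$ for each $r<k_0$.
\end{theorem}

Our last result shows that the solutions from Theorem \ref{T1} can become singular without overturning.

\begin{theorem}\label{T3}
Let $d=1$, $b=0$, and $\eps=1$. For each $\delta>0$ there is a smooth solution to \eqref{WW} on $[0,1)$ such that $\eta(t,\cdot)$ vanishes at exactly one point for each $t$, and
\[
\sup_{t<1}\|\eta(t)\|_{C^1}\le\delta,\qquad
\lim_{t\to1^-}\|\partial_x^2\eta(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

\emph{Remark.}
Adding variables on which the solution does not depend gives curvature blow-up for every $d$. The dry point is essential in our construction, and we make no claim about blow-up under \eqref{hmin}.

\bigskip
\textbf{Overview of the proofs.}
We differentiate the potential along the surface, but freeze the slope while doing so. That is, we use the operators
\begin{equation}\label{Top}
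\cT^\alpha\coloneqq\sum_{\beta\le\alpha}\binom\alpha\beta
(\eps\nabla\eta(x))^\beta\,\partial_x^{\alpha-\beta}\partial_y^{|\beta|}
\qquad(\alpha\in\mathbb N_0^d),
\end{equation}
and their analogs $\cT_b^\alpha$ with $b$ in place of $\eta$. The trace $(\cT^\alpha\phi)^+$ is a version of Alinhac's good unknown (see \cite{La13}). The function $\cT^\alpha\phi$ is harmonic up to lower order terms, but it violates the boundary condition on the bottom at top order. The violation carries the factor $N^+-N^-$, which is $O(\eps\sqrt h)$ because the two graphs do not cross. A weighted Rellich identity shows that $\sqrt h$ is exactly the weight needed to bound the resulting integral over the bottom by an integral over $\Omega$. This is Lemma \ref{Lkey}, and the other estimates in Section \ref{S2} rest on it.

In Section \ref{S3} we add the norms of the derivatives of $\eta$, weighted by $\fa$, to the kinetic energies of the good unknowns. The remaining top order terms then cancel, as they do in the classical theory. Section \ref{S4} contains the proofs of Theorems \ref{T1} and \ref{T2}. In Section \ref{S5} we construct thin puddles that start arbitrarily flat and collapse to an arbitrarily large curvature, and we join infinitely many of them to prove Theorem \ref{T3}. Some inequalities for domains between two graphs are collected in Appendix \ref{SA}.

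\bigskip
\textbf{Explanation of why touches can be allowed.}
The following heuristic is not used in the proofs. Let $d=1$, $b=0$, and $\eps=1$. On waves of frequency $\xi>0$, the operator $G$ acts roughly like $\xi\tanh(h\xi)$. Commuting $k$ derivatives with it produces an operator of size $k|h'|\xi\operatorname{sech}^2(h\xi)$ acting on the top order unknown, while the energy controls $(\xi\tanh(h\xi))^{1/2}$ acting on that unknown. The ratio of these symbols has supremum $k|h'|/\sqrt h$. If one uses only that $h'$ is bounded, this is where $h_{\min}$ enters. But the ratio is bounded for each non-negative $h\in C^2$ by an inequality of Glaeser \cite{Gl}, which plays a similar role for weakly hyperbolic equations \cite{Ol}. It is unbounded near a positive contact angle.

\section{Estimates on velocity potentials}\label{S2}

We write $\|\cdot\|$ and $\|\cdot\|_\Omega$ for the norms in $L^2(\bbT^d)$ and $L^2(\Omega)$. Constants $C$ may depend on $d,b,M$, and the numbers of derivatives involved, but never on $\eps$ or $\min h$. Until Lemma \ref{Lext} all functions are smooth, $\eta>b$, $\|\eta\|_{C^3}\le M$, and $F=\cH f$. We let $\nu W\coloneqq N^-\cdot(\nabla W)^-$ and
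\[
A_j(F)\coloneqq\sum_{i=1}^j\big(\|(\nabla^iF)^+\|+\|(\nabla^iF)^-\|\big),\qquad
I_j(F)\coloneqq\eps^{-1/2}\|\nabla^jF\|_\Omega ,
\]
and we drop $F$ from this notation when it is clear. Since the derivatives of $F$ are harmonic, \eqref{A4} and Green's identity give for $j\ge1$
\begin{equation}\label{IA}
I_j\le CA_j\qquad\text{and}\qquad \eps I_{j+1}^2\le CA_jA_{j+1}.
\end{equation}

We will also use the norm
\[
\|f\|_X^2\coloneqq\|f\|^2+\eps^{-1}\int_{\bbT^d}f\,Gf\,dx=\|f\|^2+\eps^{-1}\|\nabla F\|_\Omega^2 .
\]
By the Dirichlet principle, $\|W^+\|_X^2\le\|W^+\|^2+\eps^{-1}\|\nabla W\|_\Omega^2$ for any $W$. Integration in $y$ shows that $\|F\|_\Omega\le C\eps^{1/2}\|f\|_X$. So taking $W$ to be $f(x)$, $g(x)F$, and $\nabla^jF$ yields
\begin{equation}\label{Xn}
\|f\|_X\le C\|f\|_{H^1},\qquad \|gf\|_X\le C\|g\|_{C^1}\|f\|_X,\qquad
\|(\nabla^jF)^+\|_X\le C(A_j+I_{j+1}).
\end{equation}

Let us record three properties of the operators \eqref{Top}, which $\cT_b^\alpha$ also has (with the bottom in place of the surface). Let $j=|\alpha|\ge1$. First, the chain rule gives
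\begin{equation}\label{chain}
\partial^\alpha(W^+)=(\cT^\alpha W)^+
+\eps\sum c\,\partial^{\gamma_1}\eta\cdots\partial^{\gamma_r}\eta\,(\partial^\gamma W)^+ .
\end{equation}
The sum is finite, and in each term $c$ is a polynomial in $\eps$ and $\nabla\eta$, $r\ge1$, $|\gamma_l|\ge2$, $|\gamma|\ge1$, and $|\gamma|+\sum_l(|\gamma_l|-1)=j$. For $j\ge2$, the terms with $|\gamma|=1$ add up to $\eps\,\partial^\alpha\eta\,W_y^+$.

Second, at each point of $\overline\Omega$ we have
\begin{equation}\label{nonchar}
|\nabla^{j+1}F|\le C\sum_{|\alpha|=j}|\cT^\alpha\nabla F| .
\end{equation}
Indeed, freeze $\nabla\eta$ at that point and write $\Delta$ in terms of $\partial_y$ and the $\partial_i+\eps\partial_i\eta\,\partial_y$. The coefficient of $\partial_y^2$ is $|N^+|^2\ge1$, so $\Delta F=0$ allows us to eliminate all but at most one $\partial_y$ from any derivative of $F$.

Third, the first and second derivatives of the coefficients of $\cT^\alpha$ are $O(\eps)$. So for $W=\cT^\alpha F$ and $K\coloneqq A_j+I_{j+1}$ we get from \eqref{IA}
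\begin{equation}\label{almost}
|\nabla W-\cT^\alpha\nabla F|\le C\eps|\nabla^jF|,\qquad
\|\nabla W\|_\Omega\le C\eps^{1/2}K,\qquad
\|\Delta W\|_\Omega\le C\eps^{3/2}K .
\end{equation}

The next lemma is where non-crossing of the surface and the bottom is used.

\begin{lemma}\label{Lkey}
If $|\alpha|=j\ge1$, then $\|\nu\,\cT^\alpha F\|\le C\eps(A_j+I_{j+1})$.
\end{lemma}

\begin{proof}
Apply $\partial^\alpha$ to $N^-\cdot(\nabla F)^-=0$. By \eqref{chain} for the bottom, each term other than $N^-\cdot(\cT_b^\alpha\nabla F)^-$ contains a factor $\eps$ and at most $j$ derivatives of $F$. With \eqref{almost} this gives
\begin{equation}\label{nub}
\|\nu\,\cT_b^\alpha F\|\le C\eps A_j .
\end{equation}
We now use \eqref{A3} with $W=\cT_b^\alpha F$. By \eqref{almost} and \eqref{nub}, its right-hand side is at most $C\eps K^2$. Summing over $|\alpha|=j$ and using \eqref{nonchar} and \eqref{almost} for $\cT_b^\alpha$, we find that
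\begin{equation}\label{sqrth}
\|\sqrt h\,(\nabla^{j+1}F)^-\|\le CK .
\end{equation}
The coefficients of $\cT^\alpha$ and $\cT_b^\alpha$ differ by at most $C|N^+-N^-|=C\eps|\nabla h|$, which is at most $C\eps\sqrt h$ by \eqref{A1}. Hence
\[
|\nu\,\cT^\alpha F-\nu\,\cT_b^\alpha F|\le C\eps\sqrt h\,|(\nabla^{j+1}F)^-|+C\eps|(\nabla^jF)^-| ,
\]
and the claim follows from \eqref{nub} and \eqref{sqrth}.
\end{proof}

\begin{proposition}\label{Pell}
Let $j\ge1$ and $f_\alpha\coloneqq(\cT^\alpha F)^+$. Then
\begin{enumerate}
\item[(a)] $A_j\le C\sum_{1\le|\alpha|\le j}\|f_\alpha\|$;
\item[(b)] $\|Gf_\alpha-N^+\cdot(\cT^\alpha\nabla F)^+\|\le C\eps(A_j+I_{j+1})$ when $|\alpha|=j$;
\item[(c)] $I_{j+1}\le CA_j+C\sum_{|\alpha|=j}\|f_\alpha\|_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $j=1$ this is \eqref{A2} with $W=F$. Assume it for some $j$, and let $W=\cT^\alpha F$ with $|\alpha|=j$. Then \eqref{A2}, \eqref{almost}, and Lemma \ref{Lkey} give
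\[
\|(\nabla W)^\pm\|\le C\|\nabla f_\alpha\|+C\eps K,
\]
and we also have $\|\partial_if_\alpha-f_{\alpha+e_i}\|\le C\eps A_j$. So by \eqref{nonchar} and \eqref{almost},
\[
A_{j+1}\le C\sum_{|\alpha|=j+1}\|f_\alpha\|+CA_j+C\eps I_{j+1}.
\]
By \eqref{IA}, the last term is at most $\frac12A_{j+1}+CA_j$, and the induction step follows.

(b) Let $W=\cT^\alpha F$ and $Q\coloneqq W-\cH f_\alpha$. Then $Q^+=0$, $\nu Q=\nu W$, and $\Delta Q=\Delta W$. Integration in $y$ gives $\|Q^-\|\le C\eps^{1/2}\|\nabla Q\|_\Omega$ and $\|Q\|_\Omega\le C\eps\|\nabla Q\|_\Omega$. Therefore
\[
\|\nabla Q\|_\Omega^2=-\int_{\bbT^d}Q^-\,\nu W-\int_\Omega Q\,\Delta W\le C\eps^{3/2}K\|\nabla Q\|_\Omega .
\]
Now \eqref{A2} applied to $Q$ yields $\|(\nabla Q)^+\|\le C\eps K$. Since
\begin{equation}\label{GQ}
N^+\cdot(\nabla W)^+=Gf_\alpha+N^+\cdot(\nabla Q)^+ ,
\end{equation}
(b) follows from \eqref{almost}.

(c) We have $\|W^\pm\|\le CA_j$ and $\|W\|_\Omega\le C\eps^{1/2}A_j$. So Green's identity, \eqref{GQ}, \eqref{almost}, and Lemma \ref{Lkey} give
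\[
\|\nabla W\|_\Omega^2=\int_{\bbT^d}\big(f_\alpha\,N^+\cdot(\nabla W)^+-W^-\,\nu W\big)-\int_\Omega W\Delta W
\le\eps\|f_\alpha\|_X^2+C\eps A_jK .
\]
By \eqref{nonchar} and \eqref{almost} we obtain $I_{j+1}^2\le C\sum_{|\alpha|=j}\|f_\alpha\|_X^2+CA_j(A_j+I_{j+1})$, which implies (c).
\end{proof}

\begin{corollary}\label{Csob}
Let $n\ge k_0-1$ and $\|\eta\|_{H^n}\le M$. For $1\le i\le j\le n$ we have
\[
\|(\nabla^iF)^\pm\|_{H^{j-i}}\le C\|f\|_{H^j}.
\]
In particular, $\|Gf\|_{H^{j-1}}\le C\|f\|_{H^j}$, and $\|\nabla^iF\|_{L^\infty(\Omega)}\le C\|f\|_{H^{i+s}}$ for $1\le i\le n-s$.
\end{corollary}

\begin{proof}
We use induction on $j$, with $j=1$ given by Proposition \ref{Pell}(a). Consider a product $\partial^{\gamma_1}\eta\cdots\partial^{\gamma_r}\eta\,(\partial^\gamma F)^+$ with all $|\gamma_l|\ge2$, $\ell\coloneqq\sum_l(|\gamma_l|-1)\ge1$, and $1\le|\gamma|\le j-\ell$. Its last factor is bounded in $H^{\ell-1}$ by $C\|f\|_{H^{j-1}}$. If $\ell<n-s$, then all the other factors are bounded in $L^\infty$. If $\ell\ge n-s$, then $H^{\ell-1}\subseteq L^\infty$. Since $\ell\le n-1$, the other factors are then bounded in $L^2$, and all but at most one of them in $L^\infty$. In both cases the product has $L^2$-norm at most $C\|f\|_{H^{j-1}}$.

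So \eqref{chain} with $W=F$ and Proposition \ref{Pell}(a) give $A_j\le C\|f\|_{H^j}$. Then \eqref{chain} with $W=\nabla^iF$ and $|\alpha|\le j-i$, and its version for the bottom, complete the induction step. The $L^\infty$ bound follows from the maximum principle.
\end{proof}

Let $n$ and $\eta$ be as in the corollary. Suppose that $f$ and the surface $\eps\eta$ depend on a parameter $\theta$, while the bottom $\eps b$ does not. Differentiating the boundary value problem for $F$ gives
\begin{equation}\label{shape}
\partial_\theta F=\cH\big(\partial_\theta f-F_y^+\partial_\theta(\eps\eta)\big),\qquad
\partial_\theta(\nabla^iF)^+=(\nabla^i\partial_\theta F)^++(\nabla^iF_y)^+\partial_\theta(\eps\eta).
\end{equation}
So for $s\le j\le n-1$ and $1\le i\le j$, Corollary \ref{Csob} shows that
\begin{equation}\label{lip}
\|\partial_\theta(\nabla^iF)^+\|_{H^{j-i}}\le C\|\partial_\theta f\|_{H^j}+C\|\partial_\theta(\eps\eta)\|_{H^j}\|f\|_{H^{j+1}} .
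\end{equation}
The divergence theorem and \eqref{shape} also give the well-known formulas (see \cite{La05})
\begin{equation}\label{Gdiv}
Gf=-\nabla\cdot\int_{\eps b}^{\eps\eta}\nabla_xF\,dy,\qquad
\partial_\theta(Gf)=G\big((\partial_\theta F)^+\big)-\nabla\cdot\big(\partial_\theta(\eps\eta)(\nabla_xF)^+\big).
\end{equation}

We write \eqref{WW} as $\partial_tz=\cF(z)$ with $\cF=(\cF_1,\cF_2)$, and \eqref{SV} as $\partial_tz=\cF^0(z)$. Since $\nabla\psi=V+\eps B\nabla\eta$ and $G\psi=B-\eps V\cdot\nabla\eta$, we have
\begin{equation}\label{F2}
\cF_2=-\eta-\frac12|\nabla\psi|^2+\frac12|N^+|^2B^2=-\eta-\frac12|(\nabla\phi)^+|^2+B\,G\psi .
\end{equation}

\begin{lemma}\label{Lpt}
Let $n\ge k_0-1$ and $\|z\|_{H^n}\le M$. Then
\begin{enumerate}
\item[(a)] $\|\cF(z)\|_{C^{n-s-2}}\le C$ and $\|\cF(z)-\cF^0(z)\|_{C^1}\le C\eps^2$;
\item[(b)] $|\cF_1(z)+V\cdot\nabla h|\le Ch$;
\item[(c)] $|\fa-1|\le C\eps$, and $\fa\ge C^{-1}$ if $b=0$;
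\item[(d)] if $z'=(\eta',\psi')$ satisfies $\eta'>b$ and $\|z'\|_{H^n}\le M$, then
\[
\|\cF(z')-\cF(z)-d\cF(z)(z'-z)\|_{H^1}\le C\|z'-z\|_{H^{s+2}}^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary \ref{Csob}, $\nabla^i\phi$ is bounded for $1\le i\le n-s$, and $n-s\ge5$.

(a) For $\xi\in[0,1]$ let $y_\xi\coloneqq\eps(b+\xi h)$. By \eqref{Gdiv},
\[
\cF_1=-\nabla\cdot\Big(h\int_0^1(\nabla_x\phi)(x,y_\xi)\,d\xi\Big),
\]
which with \eqref{F2} gives the first bound. Next,
\[
\phi_y(x,y_\xi)=\eps\nabla b\cdot(\nabla_x\phi)^-+\eps h\int_0^\xi\phi_{yy}(x,y_{\xi'})\,d\xi'
\]
is $O(\eps)$ in $C^3$. Another integration in $\xi$ shows that $\phi(x,y_\xi)-\psi$ is $O(\eps^2)$ in $C^3$. Then
\[
(\nabla_x\phi)(x,y_\xi)-\nabla\psi=\nabla\big(\phi(x,y_\xi)-\psi\big)-\phi_y(x,y_\xi)\nabla y_\xi
\]
is $O(\eps^2)$ in $C^2$, and so is $B^2$. The second bound follows.

(b) The left-hand side equals $\eps^{-1}|N^-\cdot((\nabla\phi)^+-(\nabla\phi)^-)|$, and $\nabla^2\phi$ is bounded.

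(c) The first claim follows from \eqref{press} and Corollary \ref{Csob}. If $b=0$, then $\Delta p=-|\nabla^2\phi|^2\le0$, $p^+=0$, and $p_y^-=-\eps^{-1}$. With $\lambda\coloneqq1+\|\Delta\eta\|_{L^\infty}$, the function $e^{\lambda(\eps\eta-y)}$ is subharmonic. So the maximum principle and Hopf's lemma yield
\[
\eps p\ge\lambda^{-1}e^{-\lambda\max\eta}\big(e^{\lambda(\eps\eta-y)}-1\big),
\]
and thus $\fa\ge e^{-\lambda\max\eta}$.

(d) Let $(\dot\eta,\dot\psi)\coloneqq z'-z$. Along the segment $z+\theta(z'-z)$, $\theta\in[0,1]$, we get from \eqref{shape} and \eqref{Gdiv} that $\dot\phi\coloneqq\partial_\theta\phi=\cH(\dot\psi-\eps\dot\eta\phi_y^+)$ and
\[
\partial_\theta^2\cF_1=-G\big(2\dot\eta\,\dot\phi_y^++\eps\dot\eta^2\phi_{yy}^+\big)
-\nabla\cdot\big(2\dot\eta\,(\nabla_x\dot\phi)^++\eps\dot\eta^2(\nabla_x\phi_y)^+\big).
\]
By Corollary \ref{Csob}, this has $H^s$-norm at most $C\|z'-z\|_{H^{s+2}}^2$. The same then holds for $\partial_\theta^2\cF_2$, because $\cF_2+\eta$ is a smooth function of $(\eps\nabla\eta,\nabla\psi,G\psi)$ and $\|\partial_\theta(G\psi)\|_{H^s}\le C\|z'-z\|_{H^{s+1}}$.
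\end{proof}

We now allow the depth to vanish.

\begin{lemma}\label{Lext}
Let $n\ge k_0-1$ and $s+3\le m\le n$, and let $\eta\in H^n$ satisfy $\eta\ge b$. For each $f\in H^m$, the function $F=\cH f$ from Definition \ref{D1} exists and is unique. For $1\le i<m$, the map $(\eta,f)\mapsto(\nabla^iF)^+$ extends from smooth pairs with $\eta>b$ to a continuous map from $\{\eta\ge b\}\subseteq H^n\times H^m$ to $H^{m-1-i}$. The corresponding extension of $G$ is the operator from Definition \ref{D1}.
\end{lemma}

\begin{proof}
Take smooth $(\eta_l,f_l)\to(\eta,f)$ in $H^n\times H^m$ with $\eta_l>\eta$, and let $F_l$ be the corresponding potentials. Using \eqref{lip} along segments, which stay in $\{\eta>b\}$, we see that the traces $(\nabla^iF_l)^+$ converge in $H^{m-1-i}$ and that their limits are locally Lipschitz in $(\eta,f)$.

By Corollary \ref{Csob}, $\nabla^iF_l$ is bounded for $1\le i\le3$, uniformly in $l$. So a subsequence converges on $\Omega$ to a function $F$ as in Definition \ref{D1}, whose gradient has the limiting trace over the wet set. As in Lemma \ref{Lpt}(b), we have $|Gf_l|\le C(h_l+|\nabla h_l|)$, and this tends to $0$ on the dry set.

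Finally, the difference of two functions as in Definition \ref{D1} is bounded by $Ch$. So it attains any non-zero extremum over the wet set, which is impossible by the strong maximum principle and Hopf's lemma.
\end{proof}

From now on, surface traces will mean these extensions. The bounds on them in Corollary \ref{Csob}, the resulting formulas for their $\theta$-derivatives, \eqref{lip}, and Lemma \ref{Lpt} then extend by continuity to $\eta,\eta'\ge b$ (in Lemma \ref{Lpt}(d) we only need to do so for $z'$). Also, $\fa$ and $\cF$ depend continuously on $z$, as maps from $H^{k_0-1}$ to $H^s$ and from $C^\infty$ to $C^\infty$.

\section{Uniform-in-depth energy estimates}\label{S3}

In Section \ref{S5} we will need our estimates also in an expanding frame. We therefore consider smooth solutions, with $\eta\ge b$, to the slightly more general system
\begin{equation}\label{WWo}
\partial_t\eta=\cF_1(z),\qquad \partial_t\psi=\cF_2(z)-\frac\omega2\psi-\kappa^2\eta^2,\qquad
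\eps'=-2\omega\eps,\qquad \omega'=\frac{\omega^2}2 .
\end{equation}
Here $\omega(t)\ge0$ and $\kappa\coloneqq\omega\eps\le1$, so that $\kappa'=-\frac32\omega\kappa$. We assume that either $\omega\equiv0$ or $b\equiv0$, so the bottom does not move. When $\omega\equiv0$, this is \eqref{WW}, and only that case is needed for Theorems \ref{T1} and \ref{T2}. Let
\[
P\coloneqq\cH\Big(-\eta-\kappa^2\eta^2-\frac12|(\nabla\phi)^+|^2+2\kappa\eta B\Big),\qquad
q\coloneqq P+\frac12|\nabla\phi|^2-2\omega y\phi_y .
\]
We then have the first identity in
\begin{equation}\label{qa}
q^+=-\eta-\kappa^2\eta^2,\qquad \fa\coloneqq1+2\kappa^2\eta+\eps q_y^+ ,
\end{equation}
and this definition of $\fa$ agrees with \eqref{press} when $\omega=0$.

Each assertion in this section concerns a single instant and involves only first time derivatives. By \eqref{shape} and Lemma \ref{Lext}, the quantities in it depend continuously, in the $C^\infty$ topology, on $z$ at that instant. In the proofs we may therefore assume that $\eta>b$, provided we use \eqref{WWo} only at that instant.

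Let $u\coloneqq\nabla\phi-2\omega ye_y$ and $D\coloneqq\partial_t+V\cdot\nabla$. The field $u$ is tangent to the bottom and $\partial_t(\eps\eta)=N^+\cdot u^+$. This, \eqref{shape}, and \eqref{F2} yield
\begin{equation}\label{mat}
D(W^+)=(\partial_tW+u\cdot\nabla W)^+\qquad\text{and}\qquad \partial_t\phi+\frac\omega2\phi=P .
\end{equation}

The first lemma contains the cancellation. We will apply it both to derivatives of a solution and to differences of solutions.

\begin{lemma}\label{Llin}
Assume that $\|z\|_{H^{k_0-1}}\le M_0$ and $\fa\ge M_0^{-1}$. There is $C_0$, depending only on $d,b,M_0$, such that $\|\fa\|_{C^1}\le C_0$, $|\partial_t\fa|\le C_0(1+\omega)$, and the following holds. For $Z,U\in C^1_tH^1\cap C_tH^2$ let
\[
E[Z,U]\coloneqq\int_{\bbT^d}\fa Z^2\,dx+\|U\|_X^2,\quad
R_1\coloneqq DZ-\eps^{-1}GU,\quad R_2\coloneqq DU+\frac\omega2U+\fa Z .
\]
Then
\[
\frac d{dt}E[Z,U]\le C_0\big((1+\omega)E[Z,U]+\|R_1\|^2+\|R_2\|_X^2\big).
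\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{aexp}
\fa=1+2\kappa^2\eta+\big(\eps P_y+\eps\nabla\phi\cdot\nabla\phi_y-2\kappa\phi_y-2\kappa y\phi_{yy}\big)^+ ,
\end{equation}
so Corollary \ref{Csob} bounds $\|\fa\|_{C^1}$. By Lemma \ref{Lpt}(a), $\partial_tz$ and $\partial_t(\eps\eta)$ are $O(1+\omega)$ in $H^{s+2}$. Using \eqref{lip} for $\phi$ with $j=s+2$, and then for $P$ with $j=s+1$, we find that $\partial_t\fa$ is $O(1+\omega)$ in $H^s\subseteq L^\infty$.

By density, we can assume that $Z,U$ are smooth. Let $F\coloneqq\cH U$. Since $|\nabla u|\le C(1+\omega)$, the transport theorem and \eqref{mat} give
\begin{align*}
\frac d{dt}\int_\Omega|\nabla F|^2
&\le2\int_\Omega\nabla F\cdot\nabla(\partial_tF+u\cdot\nabla F)+C(1+\omega)\|\nabla F\|_\Omega^2\\
&=2\int_{\bbT^d}DU\,GU+C(1+\omega)\|\nabla F\|_\Omega^2 .
\end{align*}
Substitute $DU=-\fa Z-\frac\omega2U+R_2$ and $DZ=\eps^{-1}GU+R_1$. Then the derivative of $\eps^{-1}\|\nabla F\|_\Omega^2$ contains the term $-2\eps^{-1}\int\fa Z\,GU$, the derivative of $\int\fa Z^2$ contains its opposite, and these cancel. We have $\eps^{-1}|\int R_2\,GU|\le\|R_2\|_X\|U\|_X$. All the other terms, including those from $\|U\|^2$, are at most $C(1+\omega)E[Z,U]+C\|R_1\|^2+C\|R_2\|^2$.
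\end{proof}

For $k\ge k_0$ let
\[
n_k\coloneqq\lfloor k/2\rfloor+s+2,\qquad U_\alpha\coloneqq(\cT^\alpha\phi)^+,\qquad
E_k\coloneqq1+\sum_{2\le|\alpha|\le k}E[\partial^\alpha\eta,U_\alpha].
\]
Note that $k_0-1\le n_k\le k-1$.

\begin{proposition}\label{Pen}
In the setting of Lemma \ref{Llin}, let $k\ge k_0$ and $\|z\|_{H^{n_k}}\le M$. Then there is $C$, depending only on $d,b,k,M_0,M$, such that
\[
C^{-1}\Lambda_k(z)^2\le E_k\le C\Lambda_k(z)^2\qquad\text{and}\qquad
\frac d{dt}E_k\le(C_0\omega+C)E_k .
\]
\end{proposition}

\begin{proof}
Write $n=n_k$ and $\Lambda=\Lambda_k(z)$. We call the components of $\nabla^{i+1}\eta$ and $(\nabla^{i+1}\phi)^+$ (for $i\ge0$) and of $(\nabla^iP)^+$ (for $i\ge1$) \emph{factors of order $i$}. By a \emph{product} we mean a product of factors whose orders add up to at most $k$, multiplied by a polynomial in $\eps,\kappa,\eta$. Corollary \ref{Csob} gives $\|P^+\|_{H^{n-1}}\le C$, and then shows that each factor of order $i\le k/2$ is bounded in $H^{n-1-i}\subseteq C^1$. At most one factor in a product has a larger order. So by \eqref{Xn}, the $L^2$-norm (resp.\ $X$-norm) of a product is at most $C$ times that of its factor of the highest order.

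\smallskip
\textbf{Equivalence of $E_k$ and $\Lambda^2$.}
For $1\le j=|\alpha|\le k$, \eqref{chain} yields
\begin{equation}\label{psiU}
\|\partial^\alpha\psi-U_\alpha\|\le C\big(1+\|\eta\|_{H^k}+A_{j-1}(\phi)\big),
\end{equation}
with $A_0\coloneqq0$. Proposition \ref{Pell}(a) and induction on $j$ now give $A_k(\phi)\le C\Lambda$. So \eqref{IA} and \eqref{Xn} show that
\begin{equation}\label{phiX}
\|(\nabla^i\phi)^+\|_X\le C\Lambda\qquad(1\le i\le k),
\end{equation}
and $E_k\le C\Lambda^2$ follows. Conversely, Proposition \ref{Pell}(a,c) bounds $A_k(\phi)+I_{k+1}(\phi)$ by $CE_k^{1/2}$, and then \eqref{psiU} does the same for $\|\psi\|_{H^k}$.

\smallskip
\textbf{Estimate for $P$.}
Let $\cR_j$ stand for any sum of products whose factors are among $\nabla^i\eta$ and $(\nabla^iP)^+$ with $i\le j-1$, and $(\nabla^i\phi)^+$ with $i\le j$. If $|\gamma|\ge1$ and $\gamma_y$ is the number of $y$-derivatives in $\partial^\gamma$, then
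\begin{equation}\label{dq}
\partial^\gamma q=\partial^\gamma P+u\cdot\nabla\partial^\gamma\phi-2\omega\gamma_y\partial^\gamma\phi
+\frac12\sum_{0<\gamma'<\gamma}\binom\gamma{\gamma'}\nabla\partial^{\gamma'}\phi\cdot\nabla\partial^{\gamma-\gamma'}\phi .
\end{equation}
Since $u^+=(\nabla\phi)^+-2\kappa\eta e_y$ and $\eps\omega=\kappa$, this shows that $\eps(\partial^\gamma q)^+=\cR_{|\gamma|+1}$. Hence \eqref{chain} with $W=q$ and \eqref{qa} give
\begin{equation}\label{Tq}
(\cT^\alpha q)^+=-\fa\,\partial^\alpha\eta+\cR_j\qquad(2\le j=|\alpha|\le k).
\end{equation}
Each $\partial_y$ in $\cT^\alpha$ comes with a factor $\eps$. So \eqref{dq} also shows that $(\cT^\alpha q-\cT^\alpha P)^+$ is an $\cR_{j+1}$ that does not contain $P$.

We claim that $A_j(P)+I_{j+1}(P)\le C\Lambda$ for $1\le j\le k-1$. For $j=1$ this follows from Corollary \ref{Csob} and \eqref{IA}. Let $2\le j\le k-1$, and assume the claim for all smaller indices. Then \eqref{Tq}, \eqref{Xn}, and \eqref{phiX} give $\|(\cT^\alpha P)^+\|_X\le C\Lambda$ for $|\alpha|=j$, where we used $\|\partial^\alpha\eta\|_X\le C\|\eta\|_{H^k}$. So the claim for $j$ follows from Proposition \ref{Pell}(a,c). We conclude that
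\begin{equation}\label{Rk}
\|\cR_k\|_X\le C\Lambda .
\end{equation}

\smallskip
\textbf{The equation for $U_\alpha$.}
Let $2\le j=|\alpha|\le k$, and consider a term in \eqref{Top}, with $\partial^\gamma=\partial_x^{\alpha-\beta}\partial_y^{|\beta|}$. By \eqref{mat} and \eqref{dq},
\[
\Big(D+\frac\omega2-2\omega|\beta|\Big)(\partial^\gamma\phi)^+=(\partial^\gamma q)^++\cR_j .
\]
We also have $D(\eps\nabla\eta)^\beta=-2\omega|\beta|(\eps\nabla\eta)^\beta+\eps^{|\beta|}D(\nabla\eta)^\beta$, and $D\nabla\eta$ is bounded in $C^1$ by Lemma \ref{Lpt}(a). Summing over $\beta$ and using \eqref{phiX}, \eqref{Tq}, and \eqref{Rk}, we obtain
\begin{equation}\label{R2}
\Big\|DU_\alpha+\frac\omega2U_\alpha+\fa\,\partial^\alpha\eta\Big\|_X\le C\Lambda .
\end{equation}

\smallskip
\textbf{The equation for $\partial^\alpha\eta$.}
Apply $\partial^\alpha$ to $\partial_t\eta=\eps^{-1}N^+\cdot(\nabla\phi)^+$ and use \eqref{chain}. When all the derivatives fall on $N^+$, we get $-V\cdot\nabla\partial^\alpha\eta$. Each remaining term, except for $\eps^{-1}N^+\cdot(\cT^\alpha\nabla\phi)^+$, contains a factor $\eps$ that cancels $\eps^{-1}$. It is therefore a product of factors $\nabla^i\eta$ and $(\nabla^i\phi)^+$ with $i\le j$, and has $L^2$-norm at most $C\Lambda$. So Proposition \ref{Pell}(b) yields
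\begin{equation}\label{R1}
\|D\partial^\alpha\eta-\eps^{-1}GU_\alpha\|\le C\Lambda .
\end{equation}
The estimate on $\frac d{dt}E_k$ now follows from Lemma \ref{Llin}, \eqref{R2}, and \eqref{R1}.
\end{proof}

\section{Existence and uniqueness of solutions to \eqref{WW}}\label{S4}

In this section $\omega=0$. We use the classical local theory in the following form (see \cite{La05,La13}, and \cite{ABZ16} for data that do not decay, including periodic ones). If $z_0\in C^\infty$, $\eta_0>b$, and $\fa(z_0)>0$, then \eqref{WW} has a smooth solution with datum $z_0$ on some time interval. We need no information on the length of that interval.

\begin{proposition}\label{Ppos}
There is $T\in(0,1]$, depending only on $d,b,M$, such that if $z_0\in C^\infty$ satisfies \eqref{data} and $\eta_0>b$, then \eqref{WW} has a smooth solution on $[0,T]$ with datum $z_0$ and
\begin{equation}\label{boot}
\eta>b,\qquad \|z\|_{H^{k_0-1}}\le2M,\qquad \fa\ge(2M)^{-1}.
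\end{equation}
For each $k\ge k_0$, $\sup_{t\le T}\Lambda_k(z(t))$ is bounded in terms of $d,b,M,k$, and $\|z_0\|_{H^{k+1}}$.
\end{proposition}

\begin{proof}
Corollary \ref{Csob} and \eqref{IA} bound $\Lambda_k(z_0)$ in terms of $\|z_0\|_{H^{k+1}}$. Consider an interval $[0,T')\subseteq[0,1]$ on which a smooth solution exists and satisfies \eqref{boot}. Since $n_{k_0}=k_0-1$, Proposition \ref{Pen} gives $\Lambda_{k_0}\le C$ there. Since $n_k\le k-1$, induction on $k$ then yields the claimed bounds on all the $\Lambda_k$.

By Lemma \ref{Lpt}(a), we have $\|z(t)-z_0\|\le Ct$. Interpolation now gives $\|z(t)-z_0\|_{H^{k_0-1}}\le Ct^{1/k_0}$. We also have $|\partial_t\fa|\le C$ by Lemma \ref{Llin}, and $|Dh|\le Ch$ by Lemma \ref{Lpt}(b), so that $\min h(t)\ge e^{-Ct}\min h(0)$.

Hence there is $T$, depending only on $d,b,M$, such that if $T'\le T$, then $z$ has a smooth limit at time $T'$ that satisfies \eqref{boot} with strict inequalities. The local theory then continues $z$ past $T'$, and the proposition follows.
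\end{proof}

The next result compares these solutions to approximate solutions that may touch the bottom.

\begin{proposition}\label{Pstab}
Let $z$ be a smooth solution to \eqref{WW} on $[0,T]\subseteq[0,1]$ satisfying \eqref{boot}. Let $z'=(\eta',\psi')\in C^1([0,T];H^1)$ satisfy $\eta'\ge b$ and $\|z'(t)\|_{H^{k_0-1}}\le M'$, and let $\varrho\coloneqq\partial_tz'-\cF(z')$. Then there is $C$, depending only on $d,b,M,M'$, such that
\[
\sup_{t\le T}\|z'(t)-z(t)\|\le C\Big(\|z'(0)-z(0)\|_{H^1}+\sup_{t\le T}\|\varrho(t)\|_{H^1}\Big).
\]
\end{proposition}

\begin{proof}
Let $\dot z=(\dot\eta,\dot\psi)\coloneqq z'-z$ and $r=(r_1,r_2)\coloneqq\partial_t\dot z-d\cF(z)\dot z$. Since $2(s+2)\le k_0-1$, Lemma \ref{Lpt}(d) and interpolation give
\begin{equation}\label{rem}
\|r\|_{H^1}\le C\|\dot z\|_{H^{s+2}}^2+\|\varrho\|_{H^1}\le C\|\dot z\|+\|\varrho\|_{H^1}.
\end{equation}
Let $U\coloneqq\dot\psi-\eps B\dot\eta$. From \eqref{Gdiv} and \eqref{WW} we compute
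\[
d\cF_1\dot z=\eps^{-1}GU-\nabla\cdot(V\dot\eta),\qquad
d\cF_2\dot z=-\dot\eta-V\cdot\nabla\dot\psi+\eps B\big(d\cF_1\dot z+V\cdot\nabla\dot\eta\big).
\]
Since \eqref{qa} and \eqref{mat} show that $\fa=1+\eps DB$, it follows that
\[
D\dot\eta-\eps^{-1}GU=r_1-\dot\eta\,\nabla\cdot V,\qquad DU+\fa\dot\eta=r_2-\eps Br_1 .
\]
We have $C^{-1}\|\dot z\|^2\le E[\dot\eta,U]\le C\|\dot z\|_{H^1}^2$. So Lemma \ref{Llin}, \eqref{Xn}, and \eqref{rem} yield
\[
\frac d{dt}E[\dot\eta,U]\le CE[\dot\eta,U]+C\|\varrho\|_{H^1}^2 ,
\]
and Gr\"onwall's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Mollify $z_0$ and add small constants to $\eta_0$ to obtain smooth data $z_{0,l}$ with $\eta_{0,l}>b$ that converge to $z_0$ in each Sobolev space containing $z_0$. For large $l$ they satisfy \eqref{data} with $2M$ in place of $M$, so Proposition \ref{Ppos} provides solutions $z_l$ on a common interval $[0,T]$. These form a Cauchy sequence in $C([0,T];L^2)$ by Proposition \ref{Pstab}, and hence in $C([0,T];H^{k_0-1})$ by interpolation. Since $\cF$ is continuous, their limit $z$ is a solution. It inherits the bounds on $\Lambda_k$ by lower semicontinuity. Lemma \ref{Lpt}(b) gives $|Dh|\le Ch$, so the dry set is transported by $V$.

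Proposition \ref{Pstab} applies to $z_l$ and any solution $z'$. Taking $l\to\infty$ yields both uniqueness and the Lipschitz estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{Lpt}(c), \eqref{data} holds with $\max\{M,2\}$ in place of $M$ when $\eps\le\eps_0$. So the $z^\eps$ exist on a common interval $[0,T]$ and are uniformly bounded in $H^{k_0}$. As in the last proof, the conclusion of Proposition \ref{Pstab} holds with $z=z^\eps$.

If $\eps'<\eps$, then Lemma \ref{Lpt}(a) shows that $z^{\eps'}$ solves \eqref{WW} with parameter $\eps$ up to an error that is $O(\eps^2)$ in $H^1$. Hence $\sup_{t\le T}\|z^\eps-z^{\eps'}\|\le C\eps^2$. By interpolation, $z^\eps$ converges in $C([0,T];H^r)$ for each $r<k_0$, and the limit solves \eqref{SV} by Lemma \ref{Lpt}(a). Any solution to \eqref{SV} with datum $z_0$ also solves \eqref{WW} up to an $O(\eps^2)$ error, so it equals that limit.
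\end{proof}

\begin{corollary}\label{Ccont}
Let $b=0$. A smooth solution to \eqref{WW} can be continued as long as its $H^{k_0+1}$-norm stays bounded. If $z$ is a smooth solution on $[0,T_1]$ and $z_{0,l}\to z(0)$ in $C^\infty$, with $\eta_{0,l}\ge0$, then the solutions with data $z_{0,l}$ exist on $[0,T_1]$ for all large $l$ and converge to $z$ in $C([0,T_1];C^\infty)$.
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{T1} and Lemma \ref{Lpt}(c). For the second, cover $[0,T_1]$ by finitely many intervals whose length is determined, via Theorem \ref{T1}, by $\sup_t\|z(t)\|_{H^{k_0+1}}+1$. On each of them in turn, the theorem gives convergence in $L^2$ and bounds in every $H^k$, and so convergence in $C^\infty$.
\end{proof}

\section{Collapsing puddles and the proof of Theorem \ref{T3}}\label{S5}

We now let $d=1$, $b=0$, and $\eps=1$ in \eqref{WW}. We will use two simple observations. First, the values of $G\psi$ on a component of the wet set depend only on the values of $z$ on that component. Second, on a dry interval we have $B=0$ and $V=\psi_x$, and \eqref{WW} reduces to $\psi_t+\frac12\psi_x^2=0$. There $\psi$ is determined by its initial values along the straight characteristics. In particular, solutions that agree near the ends of a moving dry interval can be cut and pasted there.

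The pair $(0,x^2/2t)$ is a solution on $\bbR$, with no fluid. The next lemma shows that a small puddle placed in this flow spreads out and flattens, however curved it is at first. Expansion has long been used to obtain global solutions in gas dynamics \cite{Se}. To close the argument, we interpolate against high norms whose growth rate does not depend on the number of derivatives, as Rodnianski and Speck did for Einstein's equations \cite{RS}.

\begin{lemma}\label{Lpud}
Let $r\in(0,\frac12]$, and let $\rho\in C^\infty(\bbR)$ be positive on $(-r,r)$ and zero elsewhere. Let $j\in\mathbb N$ and $\delta,t_0\in(0,1]$. For all small enough $\tau>0$ there is a smooth solution to \eqref{WW} on $[\tau,1+\tau]\times\bbR$ such that $\eta$ and $\tilde\psi\coloneqq\psi-x^2/2t$ vanish for $|x|\ge rt$, and
\[
\eta(\tau,x)=\tau^2\rho(x/\tau),\qquad
\sup_{t\ge\tau}\|\eta(t)\|_{C^1}\le\delta,\qquad
\sup_{t\ge t_0}\|(\eta,\tilde\psi)(t)\|_{C^j}\le\delta .
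\]
\end{lemma}

\begin{proof}
At time $\tau$ take $\eta=\tau^2\rho(x/\tau)$ and $\psi=(x^2-\eta^2)/2\tau$. To solve \eqref{WW} for a short time, we cut off $\psi$ outside $[-2,2]$ and apply Theorem \ref{T1}. The above observations show that the wet set is $\{|x|<rt\}$ and that $\psi=x^2/2t$ just outside of it. We can repeat this, so the solution continues up to time $1+\tau$ unless its $H^{k_0+1}$-norm on the wet set becomes unbounded.

\smallskip
\textbf{The expanding frame.}
Let $m\coloneqq\tau^3$ and $(\hat x,\hat y)\coloneqq(x,y)/t$. Define
\[
\eps\coloneqq\frac m{t^2}\le\tau,\qquad \omega\coloneqq\sqrt{\frac tm},\qquad
\sigma\coloneqq\int_\tau^t\frac{dt'}{t'\omega(t')}\le2\tau,
\]
so that $\kappa=\omega\eps=(\tau/t)^{3/2}\le1$, $\partial_\sigma\eps=-2\omega\eps$, and $\partial_\sigma\omega=\omega^2/2$. (This $\eps$ is the parameter of the new frame.) We write
\begin{equation}\label{ansatz}
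\eta=\frac mt\,\hat\eta(\sigma,\hat x),\qquad
\phi=\frac{x^2-y^2}{2t}+\sqrt{mt}\,\hat\phi(\sigma,\hat x,\hat y).
\end{equation}
Then $\hat\phi$ is harmonic on $\{0<\hat y<\eps\hat\eta\}$, with $\hat\phi_{\hat y}=0$ on the bottom. Let $\hat\psi$ be its surface trace. The pair $\hat z\coloneqq(\hat\eta,\hat\psi)$ is supported in $[-r,r]$, so we can consider it on $\bbT$, and it equals $\hat z_0\coloneqq(\rho,0)$ at $\sigma=0$. With $\hat G$ the Dirichlet-Neumann operator of the new domain, direct computation gives $\nabla\phi=(\hat x,-\hat y)+\omega^{-1}\nabla\hat\phi$ and
\begin{align*}
\omega(\eta_t-G\psi)&=\eps\hat\eta_\sigma-\hat G\hat\psi,\\
\omega^2\Big(\phi_t+\frac12|\nabla\phi|^2+y\Big)
&=\hat\phi_\sigma+\frac\omega2\hat\phi+\frac12|\nabla\hat\phi|^2-2\omega\hat y\hat\phi_{\hat y}+\frac{\hat y}\eps+\omega^2\hat y^2 .
\end{align*}
By \eqref{WW} and \eqref{F2}, the left-hand sides vanish on the surface. So \eqref{shape} and \eqref{F2} show that $\hat z$ solves \eqref{WWo}, with $\sigma$ as time.

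\smallskip
\textbf{A bootstrap argument.}
Let $M_0\coloneqq\|\rho\|_{H^{k_0-1}}+2$, and let $C_0$ be the corresponding constant from Lemma \ref{Llin}. Fix $k$ so large that $n\coloneqq n_k\ge\max\{k_0+1,j+1\}$ and that $\theta\coloneqq3/(k-n+3)$ satisfies $(1+C_0)\theta\le\frac12$. The constants $C$ below depend on $\rho$ and $k$, but not on $\tau$.

Consider a time interval starting at $\tau$ on which $\|\hat z-\hat z_0\|_{H^n}\le1$. Since $|\hat\phi_{\hat y}|\le\hat y\|\nabla^2\hat\phi\|_{L^\infty}\le C\eps$, \eqref{aexp} gives $\fa\ge1-C\tau\ge\frac12$ if $\tau$ is small. So Proposition \ref{Pen} applies, and since $\omega\,d\sigma=dt/t$, it yields
\[
\|\hat z\|_{H^k}^2\le CE_k\le C(t/\tau)^{C_0}\le C\tau^{-C_0}.
\]
On the other hand, Lemma \ref{Lpt}(a) with $s=1$ shows that $\partial_\sigma\hat\eta$ and $\partial_\sigma\hat\psi+\frac\omega2\hat\psi$ are bounded in $H^{n-3}$. Since $\omega\ge0$, $\hat\psi(0)=0$, and $\sigma\le2\tau$, we obtain $\|\hat z-\hat z_0\|_{H^{n-3}}\le C\tau$. Interpolation now gives
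\[
\|\hat z-\hat z_0\|_{H^n}\le C\tau^{1-\theta}\tau^{-C_0\theta}\le C\tau^{1/2},
\]
which is less than $\frac12$ for small $\tau$. Hence the solution exists on $[\tau,1+\tau]$ and $\|\hat z-\hat z_0\|_{H^n}\le1$ there.

By \eqref{ansatz} we have $\eta_x=\eps\hat\eta_{\hat x}$ and $\tilde\psi=\sqrt{mt}\,\hat\psi-\eta^2/2t$. So $\|\eta\|_{C^1}\le C\tau$ for $t\ge\tau$, and $\|(\eta,\tilde\psi)\|_{C^j}\le Ct_0^{-j-3}\tau^{3/2}$ for $t\ge t_0$. The lemma follows.
\end{proof}

The system \eqref{WW} is invariant under the time reversal $(\eta,\psi)(t)\mapsto(\eta,-\psi)(1+\tau-t)$. Since the bottom is flat, it is also invariant under translations, Galilean transformations, and addition of constants to $\psi$. Suppose now that a solution is initially dry on an interval of length $4r$, and that $\psi_{xx}(0)=-(1+\tau)^{-1}$ there. Along the characteristics from that interval, it is an image of $(0,x^2/2t)$ under these symmetries. We can therefore replace it there by the corresponding image of the solution from Lemma \ref{Lpud}, centered in the interval. We call this \emph{inserting a puddle}. At time $1$, the puddle has $\|\eta_{xx}\|_{L^\infty}=\|\rho''\|_{L^\infty}$. Accumulating infinitely many such pieces at a point is in the spirit of the gluing argument of Bourgain and Li \cite{BL}.

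\begin{proof}[Proof of Theorem \ref{T3}]
Assume that $\delta\le1$. For $l\ge1$ let $S_l\coloneqq[2\cdot4^{-l},3\cdot4^{-l}]$ and $\delta_l\coloneqq2^{-l-1}\delta$. Pick smooth $\zeta_l\ge0$ with pairwise disjoint supports that do not contain $0$, such that $\zeta_l=1$ on $S_l$. Pick also $\rho_l$ as in Lemma \ref{Lpud}, with $r=4^{-l-1}$ and $\|\rho_l''\|_{L^\infty}\ge l$. Then choose $\tau_l>0$ so small that the lemma applies with $(\rho,j,\delta,t_0)=(\rho_l,l,\delta_l,\frac1l)$, and that $\tau_l\|\zeta_l\|_{C^l}\le2^{-l}$.

\smallskip
\textbf{The background flow.}
Let $w_0\in C^\infty(\bbT)$ be non-negative, with zero set $\{0\}\cup\bigcup_lS_l$, and let
\[
w\coloneqq\lambda w_0+\sum_{l\ge1}\frac{\tau_l}{1+\tau_l}\zeta_l ,
\]
where $\lambda>0$ is such that $\int_\bbT w=2\pi$. Then $w$ is smooth, $w(0)=0$, and $w>0$ elsewhere. Let $\psi_*\in C^\infty(\bbT)$ solve $\psi_*''=w-1$, so that $\psi_*''=-(1+\tau_l)^{-1}$ on $S_l$. The characteristic map $x\mapsto x+t\psi_*'(x)$ has derivative $1-t+tw$. Hence the dry solution $z^{(0)}$ with datum $(0,\psi_*)$ is smooth on $[0,1)$, and it is smooth up to time $1$ away from the characteristic $\Gamma$ starting at $0$.

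\smallskip
\textbf{Adding the fluid.}
We now construct smooth solutions $z^{(l)}$ on $[0,1)$ for $l\ge1$. Each of them will be smooth up to time $1$ away from $\Gamma$, its initial dry set will be $[-4^{-l},4^{-l}]$, and we will have $\psi^{(l)}(0)=\psi_*$ on that interval.

Given $z^{(l-1)}$, first insert the puddle with profile $\rho_l$ in $S_l$, which lies inside its dry set. Next pick $v\in C_c^\infty((-4^{-l},4^{-l}))$ with $v''(0)>0$, so small that $w+v''>0$ on $[-4^{-l},4^{-l}]$, and add it to the initial $\psi$. This changes the solution only along the dry characteristics from $\operatorname{supp}v$, and makes it smooth on $[0,1]$.

Now add to the initial $\eta$ a small multiple of a smooth non-negative function whose zero set is $[-4^{-l},4^{-l}]$. By Corollary \ref{Ccont}, the solution with the new datum exists on $[0,1]$, and it is $\delta_l$-close to the previous one in $C([0,1];C^{l+2})$ if the multiple is small enough. The two solutions coincide along the characteristics from $[-4^{-l},4^{-l}]$. We finally subtract $v$ from the initial $\psi$, which undoes the change along those characteristics, and call the result $z^{(l)}$.

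\smallskip
\textbf{Passing to the limit.}
We have
\[
z^{(l)}-z^{(l-1)}=y_l+e_l ,
\]
where $y_l$ is the change due to the insertion of the puddle and $\|e_l(t)\|_{C^{l+2}}\le\delta_l$ for $t<1$. By Lemma \ref{Lpud}, $\|y_l(t)\|_{C^l}\le\delta_l$ for $t\le1-\frac1l$, and the first component of $y_l$ has $C^1$-norm at most $\delta_l$ for all $t\le1$. So $z^{(l)}$ converges in $C([0,T];C^\infty)$ for each $T<1$. The limit $z=(\eta,\psi)$ is a smooth solution on $[0,1)$ with $\|\eta\|_{C^1}\le2\sum_l\delta_l=\delta$. Its initial surface vanishes only at $0$, so its dry set is a single point at each time.

The $y_l(t)$ have pairwise disjoint supports, and $\|\sum_le_l(t)\|_{C^2}\le\delta$. Each $y_l$ is smooth up to time $1$, and so for every $l$,
\[
\liminf_{t\to1^-}\|\eta_{xx}(t)\|_{L^\infty}\ge\|\rho_l''\|_{L^\infty}-\delta\ge l-1 .
\]
This finishes the proof.
\end{proof}

\appendix

\section{Inequalities on domains between two graphs}\label{SA}

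The first bound below is Glaeser's inequality \cite{Gl}. The next two come from the Rellich identity, whose use for water waves is classical (see, e.g., \cite{AA}). The notation is that of Section \ref{S2}.

\begin{lemma}
Let $\eta>b$ be smooth with $\|\eta\|_{C^3}\le M$, and let $W\in C^\infty(\overline\Omega)$. There is $C$, depending only on $d,b,M$, such that
\begin{gather}
|\nabla h|^2\le Ch,\label{A1}\\
\|(\nabla W)^+\|^2+\|(\nabla W)^-\|^2\le C\big(\|\nabla(W^+)\|^2+\|\nu W\|^2+\|\nabla W\|_\Omega\|\Delta W\|_\Omega\big),\label{A2}\\
\eps\|\sqrt h\,(\nabla W)^-\|^2\le C\big(\|\nabla W\|_\Omega^2+\eps\|\nu W\|^2+\eps^2\|\Delta W\|_\Omega^2\big),\label{A3}\\
\|W\|_\Omega^2\le C\eps\big(\|W^+\|^2+\|W^-\|^2\big)\qquad\text{if }\Delta W=0 .\label{A4}
\end{gather}
\end{lemma}

\begin{proof}
With $L\coloneqq1+\|\nabla^2h\|_{L^\infty}$, Taylor's formula gives
\[
0\le h\big(x-L^{-1}\nabla h(x)\big)\le h(x)-\frac{|\nabla h(x)|^2}{2L},
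\]
which is \eqref{A1}.

The vector field $Y\coloneqq|\nabla W|^2e_y-2W_y\nabla W$ has divergence $-2W_y\Delta W$, and
\begin{align*}
N^+\cdot Y^+&=|\nabla(W^+)|^2-|N^+|^2(W_y^+)^2,\\
N^-\cdot Y^-&=|(\nabla W)^-|^2-2W_y^-\,\nu W\ge\tfrac12|(\nabla W)^-|^2-2|\nu W|^2 .
\end{align*}
The divergence theorem gives
\[
\int_{\bbT^d}\big(|N^+|^2(W_y^+)^2+N^-\cdot Y^-\big)=\|\nabla(W^+)\|^2+2\int_\Omega W_y\Delta W .
\]
Since $(\nabla_xW)^+=\nabla(W^+)-\eps W_y^+\nabla\eta$, this proves \eqref{A2}. Applying the divergence theorem to $(\eps\eta-y)Y$ instead, we obtain
\[
\eps\int_{\bbT^d}h\,N^-\cdot Y^-=\int_\Omega\big(N^+\cdot Y+2(\eps\eta-y)W_y\Delta W\big),
\]
and \eqref{A3} follows because $0\le\eps\eta-y\le C\eps$ on $\Omega$.

Finally, let $\chi\ge0$ solve $-\Delta\chi=1$ on $\Omega$ with $\chi^\pm=0$. Let $\ell$ be either $\eps\eta-y$ or $y-\eps b$, and let $\lambda\coloneqq\eps^{-1}+\|\Delta\ell\|_{L^\infty}$. Since $|\nabla\ell|\ge1$ and $0\le\lambda\ell\le C$, we have
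\[
-\Delta(1-e^{-\lambda\ell})=\lambda e^{-\lambda\ell}\big(\lambda|\nabla\ell|^2-\Delta\ell\big)\ge C^{-1}\eps^{-2}.
\]
The maximum principle yields $\chi\le C\eps^2(1-e^{-\lambda\ell})\le C\eps\ell$, so $|\nabla\chi|\le C\eps$ on $\partial\Omega$. If $W$ is harmonic, then $W^2$ is subharmonic, and Green's identity gives $\int_\Omega W^2\le\int_{\partial\Omega}W^2|\nabla\chi|$. This proves \eqref{A4}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} S. Agrawal and T. Alazard, \emph{Refined Rellich boundary inequalities for the derivatives of a harmonic function}, Proc. Amer. Math. Soc. 151 (2023).

\bibitem{ABZ14} T. Alazard, N. Burq, and C. Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014).

\bibitem{ABZ16} T. Alazard, N. Burq, and C. Zuily, \emph{Cauchy theory for the gravity water waves system with non-localized initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

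\bibitem{AL} B. Alvarez-Samaniego and D. Lannes, \emph{Large time existence for 3D water-waves and asymptotics}, Invent. Math. 171 (2008).

\bibitem{BL} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).

\bibitem{CFOPP} R. Camassa, G. Falqui, G. Ortenzi, M. Pedroni, and G. Pitton, \emph{Singularity formation as a wetting mechanism in a dispersionless water wave model}, Nonlinearity 32 (2019).

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and J. G\'omez-Serrano, \emph{Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. 178 (2013).

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and M. L\'opez-Fern\'andez, \emph{Rayleigh-Taylor breakdown for the Muskat problem with applications to water waves}, Ann. of Math. 175 (2012).

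\bibitem{CEG} D. C\'ordoba, A. Enciso, and N. Grubic, \emph{Finite-time singularity formation for angled-crested water waves}, preprint, 2023.

\bibitem{CS} D. Coutand and S. Shkoller, \emph{On the finite-time splash and splat singularities for the 3-D free-surface Euler equations}, Comm. Math. Phys. 325 (2014).

\bibitem{Gl} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963).

\bibitem{Ig} T. Iguchi, \emph{A shallow water approximation for water waves}, J. Math. Kyoto Univ. 49 (2009).

\bibitem{JZ} J. Jeon and A. Zlato\v s, \emph{Well-posedness and finite time singularity for touching g-SQG patches on the plane}, arXiv:2509.01687.

\bibitem{KN} T. Kano and T. Nishida, \emph{Sur les ondes de surface de l'eau avec une justification math\'ematique des \'equations des ondes en eau peu profonde}, J. Math. Kyoto Univ. 19 (1979).

\bibitem{KYZ} A. Kiselev, Y. Yao, and A. Zlato\v s, \emph{Local regularity for the modified SQG patch equation}, Comm. Pure Appl. Math. 70 (2017).

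\bibitem{La05} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005).

\bibitem{La13} D. Lannes, \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}, Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.

\bibitem{LM} D. Lannes and G. M\'etivier, \emph{The shoreline problem for the one-dimensional shallow water and Green-Naghdi equations}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{MUK} T. Makino, S. Ukai, and S. Kawashima, \emph{Sur la solution \`a support compact de l'\'equation d'Euler compressible}, Japan J. Appl. Math. 3 (1986).

\bibitem{MW} M. Ming and C. Wang, \emph{Water-waves problem with surface tension in a corner domain II: the local well-posedness}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{Ol} O. A. Oleinik, \emph{On the Cauchy problem for weakly hyperbolic equations}, Comm. Pure Appl. Math. 23 (1970).

\bibitem{dP} T. de Poyferr\'e, \emph{A priori estimates for water waves with emerging bottom}, Arch. Ration. Mech. Anal. 232 (2019).

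\bibitem{RS} I. Rodnianski and J. Speck, \emph{On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data}, J. Eur. Math. Soc. 24 (2022).

\bibitem{Se} D. Serre, \emph{Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible}, Ann. Inst. Fourier 47 (1997).

\bibitem{Wu97} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. 130 (1997).

\bibitem{Wu99} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 3-D}, J. Amer. Math. Soc. 12 (1999).

\bibitem{Z1} A. Zlato\v s, \emph{The 2D Muskat problem I: local regularity on the half-plane, plane, and strips}, arXiv:2401.14659.

\bibitem{Z2} A. Zlato\v s, \emph{The 2D Muskat problem II: stable regime small data singularity on the half-plane}, preprint, 2024.

\end{thebibliography}

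\end{document}
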